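\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\T}{\theta}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\def\e{\varepsilon}
\def\p{\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\begin{document}
\allowdisplaybreaks
\title[On the torus breakdown in averaging theory]{On the torus breakdown in averaging theory and strange attractors in the forced van der Pol equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An attracting cycle of an averaged system is expected to produce an invariant torus. We determine when this happens for relaxation cycles of analytic periodic equations with one fast and one slow variable. An explicit periodic function is attached to each jump of the cycle. If none of these functions vanishes, there is a normally hyperbolic torus for all small values of the parameter. If one of them has a simple zero, there are strange attractors for a set of parameters of positive measure accumulating at zero. As an application, we prove that the classical forced van der Pol equation has strange attractors, and that it can have infinitely many stable periodic solutions. In a suitable limit, we also find the exact threshold at which its torus breaks down.
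\end{abstract}

\keywords{averaging theory, invariant torus, strange attractor, van der Pol equation, relaxation oscillation}
\subjclass[2020]{Primary: 34C29, 34C45, 37D45; Secondary: 34E15, 37G25}

\maketitle

\section{Introduction and statements of the main results}

This paper concerns two-dimensional nonautonomous differential equations
\begin{equation}\label{main}
\dot x=f(t,x,y,\e),\qquad \dot y=\e\, g(t,x,y,\e),
\end{equation}
where $f$ and $g$ are real-analytic and $T$-periodic in $t$, and $\e>0$ is small. Invariant tori are understood in the extended phase space $\R/T\Z\times\R^2$, so they correspond to invariant closed curves of the Poincar\'e map.

When both variables are slow, the relation between averaging and tori is well understood. C\^andido and Novaes \cite{CN} showed that a Hopf bifurcation of the averaged system gives birth to a torus; see \cite{Per} for arbitrary dimension. More generally, a hyperbolic limit cycle of the averaged system gives a normally hyperbolic torus \cite{PNC,NP}; see also \cite{NP2}. These results do not tell how the torus is lost, and they do not apply to cycles of relaxation type. For such cycles only the slow variable can be averaged, along periodic solutions of the fast equation \cite{PR}.

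The model for this question is the forced van der Pol equation
\begin{equation}\label{vdp}
\ddot x+k(x^2-1)\dot x+x=E\cos\omega t .
\end{equation}
For small $k$, its torus is born in a Hopf bifurcation of the averaged system \cite{HR}. For large $k$, it is the equation in which Cartwright and Littlewood \cite{CL} found chaotic solutions, following the experiments of van der Pol and van der Mark \cite{VV}. Levinson \cite{Lev} and Levi \cite{Levi} analyzed modified equations, and Levi found infinitely many stable periodic solutions in his modification. Haiduc \cite{Ha} proved that \eqref{vdp} itself has horseshoes.

Horseshoes attract only a set of measure zero. Chaotic \emph{attractors} of \eqref{vdp} have long been seen numerically \cite{PL}. Guckenheimer, Wechselberger and Young \cite{GWY} gave a mechanism producing such attractors in relaxation oscillators, and illustrated it numerically on a variant of \eqref{vdp}. We know of no proof that \eqref{vdp} has a strange attractor for any value of its parameters.

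Our goal is a computable criterion that decides whether a relaxation cycle of the averaged system produces a torus or strange attractors, together with its verification for \eqref{vdp}.

The strategy is to show that the return map along the cycle converges to a circle map, which rotates rapidly as $\e$ varies. Limits of this kind go back to the study of saddle-node cycles by Afraimovich and Shilnikov and by Newhouse, Palis and Takens \cite{AS,NPT}. They were used to produce strange attractors in \cite{DRV,WY2,GWY}. In our setting the orbit drifts slowly through a fold of fixed points, a situation studied by normal forms in \cite{JK}. We control this passage by a distortion estimate in the spirit of Denjoy's, which identifies the circle map explicitly.

\subsection{Setting of the problem}
The time-$T$ map of \eqref{main} has the form
\[
\Pi_\e(x,y)=\big(P(x,y,\e),\ y+\e\,G(x,y,\e)\big).
\]
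We omit the argument $\e$ when it is zero. Thus $P(\cdot,y)$ is the period map of the \emph{fast equation} $\dot x=f(t,x,y,0)$, so $P_x>0$, and $G(x,y)$ is the integral of $g$ over $[0,T]$ along the solution of the fast equation starting at $x$. The \emph{averaged system} is
\begin{equation}\label{avg}
y'=G(x,y),\qquad (x,y)\in\CZ:=\{P(x,y)=x\}.
\end{equation}
We call its independent variable the slow time. We assume the following, with $i\in\Z/m\Z$.

\begin{itemize}
\item[{\bf A1.}] {\it There are disjoint compact arcs $Z_i\subset\CZ$, with endpoints $L_i\ne F_i$, such that $P_x<1$ on $Z_i\setminus\{F_i\}$, $G\neq0$ on $Z_i$, and \eqref{avg} carries $L_i$ to $F_i$.}
\item[{\bf A2.}] {\it Each $F_i$ is a nondegenerate fold: $P_x=1$, $P_{xx}\neq0$ and $P_y\neq0$ at $F_i$.}
\item[{\bf A3.}] {\it The points $F_i$ and $L_{i+1}$ have the same ordinate $\bar y_i$. The map $P$ is defined on the open segment $I_i\times\{\bar y_i\}$ between them, and this segment does not meet $\CZ$.}
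\end{itemize}

The arcs and the segments form a simple closed curve $\Gamma$, the \emph{relaxation cycle}. Each segment has a \emph{Fatou parametrization} (see Appendix). This is the analytic diffeomorphism $X_i:\R\to I_i$, unique up to a translation of $\T$, such that
\begin{equation}\label{fatou}
X_i(\T+1)=P(X_i(\T),\bar y_i),\qquad \lim_{\T\to-\infty}\frac{X_i'(\T)}{X_i(\T+1)-X_i(\T)}=1 .
\end{equation}
Let $\varphi_i(t,\T)$ be the solution of the fast equation with $y=\bar y_i$ and $\varphi_i(0,\T)=X_i(\T)$. We define the $i$-th \emph{jump function} by
\begin{equation}\label{M}
\CM_i(\T)=\frac{1}{G(L_{i+1})}\Big(G(F_i)+\int_{-\infty}^{\infty}\p_\T\big[g(t,\varphi_i(t,\T),\bar y_i,0)\big]\,dt\Big).
\end{equation}
The integral equals $\sum_{n\in\Z}\frac{d}{d\T}G(X_i(\T+n),\bar y_i)$. Hence $\CM_i$ is analytic and $1$-periodic, with mean value $1$. We fix a primitive $\Psi_i$ of $\CM_i$, so that $\Psi_i(\T+1)=\Psi_i(\T)+1$. If \eqref{main} is autonomous, then $\CM_i\equiv1$.

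\subsection{Tori and strange attractors}
By a \emph{strange attractor} we mean an attractor that supports an ergodic SRB measure with a positive Lyapunov exponent. In its presence, a set of initial conditions of positive area has a positive Lyapunov exponent. The attractors found below are of H\'enon type.

\begin{mtheorem}\label{thmA}
Assume {\bf A1}, {\bf A2} and {\bf A3}, and let $\mathcal U$ be a neighborhood of $\Gamma$.
\begin{itemize}
\item[$(i)$] Suppose that no $\CM_i$ vanishes, and let $r\geq1$. For every sufficiently small $\e>0$, the map $\Pi_\e$ has an attracting normally hyperbolic invariant closed curve of class $C^r$ in $\mathcal U$. Thus \eqref{main} has an attracting invariant torus.
\item[$(ii)$] Suppose that some $\CM_i$ has a simple zero. There is $C_0>0$ such that, for every sufficiently small $\e_0>0$, the interval $|\e-\e_0|\leq C_0\e_0^2$ contains:
\begin{itemize}
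\item[(a)] a set of positive measure for which $\Pi_\e$ has a strange attractor in $\mathcal U$;
\item[(b)] a residual subset of a subinterval for which $\Pi_\e$ has infinitely many attracting periodic orbits in $\mathcal U$.
\end{itemize}
\end{itemize}
\end{mtheorem}

The only case not covered is the degenerate one in which the jump functions have zeros and all these zeros are multiple.

\subsection{The forced van der Pol equation}
For $q\geq0$, let $w=w_q$ be the ground state of the Mathieu equation
\begin{equation}\label{mathieu}
w''+(a-2q\cos 2s)\,w=0 .
\end{equation}
This is the positive, even, $\pi$-periodic solution that exists at the lowest periodic eigenvalue $a=a_0(q)$. Put
\[
\kappa(q)=\frac1\pi\int_0^\pi\frac{w_q(0)^2}{w_q(s)^2}\,ds .
\]
By Lemma \ref{lmat} below, there is a unique $q_*>0$ with $\kappa(q_*)=1/3$. A rough numerical evaluation, which is not used in the proofs, gives $q_*\approx1.7$.

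\begin{mtheorem}\label{thmB}
Let $q>0$, $q\neq q_*$. For each sufficiently small $\Omega>0$, consider equation \eqref{vdp} with
\[
\omega=\Omega k,\qquad E=\frac{q\,\omega^3}{2k}.
\]
\begin{itemize}
\item[$(i)$] If $q<q_*$, it has an attracting normally hyperbolic invariant torus for all sufficiently large $k$.
\item[$(ii)$] If $q>q_*$, there is $C_1>0$ with the following property. For all sufficiently large $k_0$, the interval $|k-k_0|\leq C_1/k_0$ contains a set of positive measure for which \eqref{vdp} has a strange attractor. It also contains a residual subset of a subinterval for which \eqref{vdp} has infinitely many asymptotically stable periodic solutions.
\end{itemize}
Moreover, the set of $(k,\omega,E)$ for which \eqref{vdp} has a strange attractor is not a null subset of $\R^3$.
\end{mtheorem}

\begin{remark}
In Theorem \ref{thmB} the frequency is a small multiple of $k$, whereas it stays fixed in \cite{CL,Ha}. We make no statement about that limit. Nor do we claim that the strange attractors attract almost every solution.
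\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:tools} recalls the results on homoclinic tangencies and circle maps that we use. Section \ref{sec:limit} computes the singular limit of the return map. Theorem \ref{thmA} is proved in Section \ref{sec:A} and Theorem \ref{thmB} in Section \ref{sec:B}. The Appendix collects the properties of the Fatou parametrization.

\section{Homoclinic tangencies and circle maps}\label{sec:tools}

Let $\mathcal H_\al$ be an analytic family of surface diffeomorphisms with a saddle fixed point. Let $D(\T,\al)$ be the signed distance from the point of parameter $\T$ on its unstable manifold to its local stable manifold. There is a \emph{generic homoclinic tangency} at $(\T_*,\al_*)$ if, at that point,
\begin{equation}\label{tang}
D=D_\T=0,\qquad D_{\T\T}\neq0,\qquad D_\al\neq0 .
\end{equation}

\begin{theorem}[\cite{New,Rob,MV,WY1}]\label{thm:tang}
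Suppose that there is a generic homoclinic tangency at $\al_*$, that the eigenvalues satisfy $0<\lambda<1<\mu$ and $\lambda\mu<1$, and that $\log\lambda/\log\mu$ is not constant in $\al$. Then every neighborhood of $\al_*$ contains an interval in which a residual set of parameters gives infinitely many sinks. It also contains a set of positive measure of parameters giving a strange attractor. These sets lie in any prescribed neighborhood of the closure of the orbit of tangency.
\end{theorem}

The first assertion is due to Newhouse \cite{New} and Robinson \cite{Rob}; see also \cite{PT}. Generic tangencies of the same saddle are dense in the interval that they construct. Since $\log\lambda/\log\mu$ is not constant, one of these tangencies has eigenvalues in the open and dense set where Sternberg's nonresonance conditions hold. For such a tangency, the attractors were found by Mora and Viana \cite{MV}, extending \cite{BC}, and their SRB measures are provided by Wang and Young \cite{WY1}.

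\begin{theorem}[\cite{AK,MMS}]\label{thm:circle}
Let $h:\R\to\R$ be analytic and not injective, with $h(\T+1)=h(\T)+1$. Then the induced circle map has a periodic point, and all its periodic orbits of sufficiently large period are hyperbolic and repelling.
\end{theorem}

The second assertion is a theorem of Martens, de Melo and van Strien \cite{MMS}, who also proved that there are no wandering intervals. This gives the first assertion. Indeed, a map without periodic points is monotonically semiconjugate to an irrational rotation \cite{AK}. Two points with the same image would lie in one fiber of the semiconjugacy, and that fiber would be a wandering interval.

\section{The singular limit of the return map}\label{sec:limit}

On $Z_i\setminus\{F_i\}$, system \eqref{avg} is generated by the vector field
\[
W=(W_1,W_2)=G\cdot\Big(\frac{P_y}{1-P_x},\,1\Big).
\]
Fix an interior point $B_i$ of $Z_i$. Let $\tau_i'>0$ be the slow time from $B_i$ to $F_i$, and let $\tau_i''>0$ be the slow time from $L_{i+1}$ to $B_{i+1}$.

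Throughout this section, $\e=\e_j\to0^+$ is a sequence. We usually omit $j$, and arrows denote limits as $j\to\infty$. We write $\tilde\e=\e+\al\e^2$ and use the charts
\[
\mathcal C_i(u,s)=B_i+\e\big(s\,W(B_i)+(u+u_i,0)\big),\qquad u_i=\frac{P_\e-W_1}{1-P_x}\Big|_{B_i},
\]
where $P_\e$ is the partial derivative at $\e=0$. By Taylor's formula,
\begin{equation}\label{shift}
\mathcal C_i^{-1}\circ\Pi_{\tilde\e}\circ\mathcal C_i(u,s)\to(\lambda_iu,\,s+1),\qquad \lambda_i=P_x(B_i)\in(0,1),
\end{equation}
with all derivatives in $(u,s,\al)$, uniformly on compact sets.

\begin{proposition}\label{prop}
After passing to a subsequence, there are integers $N_i=N_{i,j}$ and real constants $a_i,a_i'$ such that
\[
\mathcal C_{i+1}^{-1}\circ\Pi_{\tilde\e}^{N_i}\circ\mathcal C_i(u,s)\to\big(0,\ \Psi_i(s+a_i+\tau_i'\al)+a_i'+\tau_i''\al\big),
\]
with all derivatives in $(u,s,\al)$, uniformly on compact subsets of $\R^3$. The corresponding orbit segments follow $\Gamma$ from $B_i$ to $B_{i+1}$, at a distance tending to zero. Along them, $\e\log\det D\Pi_{\tilde\e}^{N_i}$ converges to a negative constant independent of $(u,s,\al)$.
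\end{proposition}

We compare a real orbit $\bz_n=(x_n,y_n)$ of $\Pi_\e$ with a possibly complex orbit $\tilde\bz_n$ of $\Pi_{\tilde\e}$. Here $\al$ may be a convergent sequence of complex numbers, and we denote its limit by the same letter. Write
\[
\tilde\bz_n-\bz_n=(d_n,\e\, e_n).
\]
As long as $d_n$ is small and $e_n$ is bounded,
\begin{equation}\label{diff}
\begin{aligned}
d_{n+1}&=P_x\,d_n+\e P_y\,e_n+\CO(|d_n|^2+\e^2),\\
e_{n+1}&=e_n+G_x\,d_n+\e\,(G_y\,e_n+\al G)+\CO(|d_n|^2+\e^2),
\end{aligned}
\end{equation}
where the coefficients are evaluated at $(\bz_n,0)$.

\begin{lemma}\label{lslow}
Let $A,B\in Z_i\setminus\{F_i\}$, and suppose that \eqref{avg} carries $A$ to $B$ in slow time $\tau>0$. Assume that $\bz_0\to A$, $d_0\to0$, $e_0\to\sigma G(A)$ and $\e N\to\tau$. Then, for $n\leq N$, the point $\bz_n$ is uniformly $o(1)$-close to the solution of \eqref{avg} from $A$ at slow time $\e n$. Moreover, $\bz_N$ is $\CO(\e)$-close to $\CZ$, and
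\[
\frac{\tilde\bz_N-\bz_N}{\e}\to(\sigma+\tau\al)\,W(B),\qquad \frac{\bz_{N+1}-\bz_N}{\e}\to W(B).
\]
\end{lemma}

\begin{proof}
Near the arc from $A$ to $B$, write $\CZ$ as $x=\phi(y)$, and choose $\lambda<1$ larger than the maximum of $P_x$ there. Put $\bar G(y)=G(\phi(y),y)$ and $r_n=x_n-\phi(y_n)$. Then $|r_{n+1}|\leq\lambda|r_n|+C\e$, so $|r_n|\leq\lambda^n|r_0|+C\e$. The relation
\[
y_{n+1}=y_n+\e\bar G(y_n)+\CO(\e|r_n|+\e^2)
\]
is therefore an Euler scheme for \eqref{avg} whose errors have sum $o(1)$. This proves the claims about the position of $\bz_n$.

Fix $K>\max|\bar G|\,(|\sigma|+\tau|\al|+1)$, and argue for as long as $|e_n|\leq K$. By \eqref{diff}, $|d_n|\leq\lambda^n|d_0|+C\e$. Hence
\[
\varrho_n:=|d_n|^2+\e|r_n|+\e^2\leq o(1)\lambda^n+C\e^2 .
\]
Set $p_n=d_n-\e\phi'(y_n)e_n$. Since $P_x\phi'+P_y=\phi'$ on $\CZ$, we get $p_{n+1}=P_x\,p_n+\CO(\varrho_n)$. Consequently,
\[
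\sum_n(|p_n|+\varrho_n)\to0,\qquad p_n=\CO\big((n+1)\lambda^n+\e^2\big).
\]
Next,
\begin{align*}
e_{n+1}&=(1+\e\bar G'(y_n))\,e_n+\e\al\bar G(y_n)+\CO(|p_n|+\varrho_n),\\
\bar G(y_{n+1})&=(1+\e\bar G'(y_n))\,\bar G(y_n)+\CO(\varrho_n).
\end{align*}
Dividing and summing, we obtain $e_n/\bar G(y_n)=\sigma+\al\e n+o(1)$. Thus the bound $|e_n|\leq K$ persists up to $n=N$. Since $p_N=o(\e)$, the first limit follows. The second limit is the particular case $\tilde\bz_n=\bz_{n+1}$, $\al=0$, $\sigma=1$.
\end{proof}

Let $\rho>0$ be such that all $X_i$ and $\Psi_i$ are holomorphic on $|\mathrm{Im}\,\T|<\rho$, with the estimates of the Appendix.

\begin{lemma}\label{lfold}
Assume that $\bz_0\to B_i$. After passing to a subsequence, there is $a\in\R$, depending only on the real orbits, with the following property. Suppose that $d_0\to0$ and $e_0\to\sigma_0G(B_i)$, and that $\sigma=\sigma_0+\tau_i'\al$ satisfies $|\mathrm{Im}\,\sigma|<\rho$. Then there are integers $n=n_j$ such that $\e n\to\tau_i'$ and
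\[
\bz_n\to L_{i+1},\qquad d_n\to0,\qquad e_n\to G(L_{i+1})\big(\Psi_i(a+\sigma)-\Psi_i(a)\big).
\]
\end{lemma}

\begin{proof}
By a translation and reflections, assume that $F_i=(0,0)$ and that $P_{xx}>0$ and $G>0$ there. Near $F_i$, the arc $Z_i$ then lies in $\{x\leq0,\ y\leq0\}$, we have $P_y>0$, and $I_i$ lies in $x>0$. Fix a small square around the origin on which $P_x\geq1/2$, $P_y\geq c$, $G\geq c$ and $P(x,0)\geq x$, where $c>0$. Write $X=X_i$, $\Delta_n=x_{n+1}-x_n$ and $G_n=G(\bz_n,\e)$.

\smallskip
\emph{Step 1: the real orbit.} Let $\de>0$ be small, and let $A\in Z_i$ be the point near the origin with abscissa $-\de$. Choose $n_0$ so that $\e n_0$ tends to the slow time from $B_i$ to $A$. By Lemma \ref{lslow}, $\Delta_{n_0}/\e\to W_1(A)$, which is large and positive. Inside the square,
\begin{equation}\label{Delta}
\Delta_{n+1}=U_n\Delta_n+\e V_nG_n,
\end{equation}
where $U_n\geq1/2$ and $V_n\geq c$ are the means of $P_x$ and $P_y$ over the segment $[\bz_n,\bz_{n+1}]$. Therefore $\Delta_n\geq c^2\e$ for as long as the orbit stays in the square.

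Fix $\T_0$ with $X(\T_0+2)$ inside the square. Let $n^*$ be the first time after $n_0$ at which $x_n\geq X(\T_0)$. For any fixed $\eta>0$ and small $\e$, the orbit cannot cross $x=0$ while $y_n\leq-\eta$, because $P(0,y_n,\e)<0$. On the other hand, $\Delta_n\geq c\eta/2$ once $y_n\geq\eta$. Hence $n^*$ exists, $y_{n^*}\to0$ and $\e n^*\to\tau_i'$. Along a subsequence, $x_{n^*}\to X(a)$ for some $a$. Then
\[
\bz_{n^*+l}\to(X(a+l),0)\qquad\text{for every fixed }l\in\Z .
\]
Neither $n^*$ nor $a$ depends on $\de$.

\smallskip
\emph{Step 2: distortion near the fold.} Take $l$ large and $\de=X(a-l)$. For $n_0\leq n\leq n^*-l$, put
\[
\xi_n=d_n/\Delta_n,\qquad \eta_n=e_n/G_n .
\]
By Lemma \ref{lslow}, $\xi_{n_0}$ and $\eta_{n_0}$ have the same limit, equal to $\sigma+\CO(\de)$.

Suppose that $|\xi_n|,|\eta_n|\leq|\sigma|+1$. Then $|d_n|+\e=\CO(\Delta_n)$, and \eqref{diff} gives
\[
d_{n+1}=U_nd_n+\e V_ne_n+\CO(\Delta_n^2),\qquad e_{n+1}=e_n+\CO(\Delta_n).
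\]
Also $G_{n+1}=G_n+\CO(\Delta_n)$. Divide by \eqref{Delta} and by $G_{n+1}$, respectively, and use $\Delta_{n+1}\geq\Delta_n/2$. With $t_n=U_n\Delta_n/\Delta_{n+1}\in(0,1)$, we get
\[
\xi_{n+1}=t_n\xi_n+(1-t_n)\eta_n+\CO(\Delta_n),\qquad \eta_{n+1}=\eta_n+\CO(\Delta_n).
\]
The implied constants do not depend on $\de$ or $\e$. Thus $\max(|\xi_n-\sigma|,|\eta_n-\sigma|)$ grows by at most $C\Delta_n$ at each step. The $\Delta_n$ are positive and their sum is at most $3\de$. For small $\de$ the assumed bound therefore persists, and
\begin{equation}\label{exit}
\limsup_{j\to\infty}\big(|\xi_{n^*-l}-\sigma|+|\eta_{n^*-l}-\sigma|\big)\leq C\de .
\end{equation}

\smallskip
\emph{Step 3: the jump.} By \eqref{exit} and \eqref{affine}, we can write $\tilde x_{n^*-l}=X(a-l+\sigma_l)$ and $e_{n^*-l}=\sigma_l'\,G(F_i)$, where
\[
\lim_{l\to\infty}\limsup_{j\to\infty}\big(|\sigma_l-\sigma|+|\sigma_l'-\sigma|\big)=0 .
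\]
Over any fixed number of further steps, the recursion converges to
\[
\tilde x\mapsto P(\tilde x,0),\qquad e\mapsto e+G(\tilde x,0)-G(x,0).
\]
Fix $l'\geq0$, iterate $l+l'$ times, and let first $j$ and then $l$ tend to infinity. Using \eqref{decay}, we obtain $\tilde x_{n^*+l'}\to X(a+l'+\sigma)$ and
\[
e_{n^*+l'}\to\sigma G(F_i)+\sum_{n<l'}\big[G(X(a+n+\sigma),0)-G(X(a+n),0)\big].
\]
By \eqref{M}, the right-hand side tends to $G(L_{i+1})\int_a^{a+\sigma}\CM_i$ as $l'\to\infty$. It remains to take $n=n^*+l'$, with $l'\to\infty$ slowly enough as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Take $\bz_0=\mathcal C_i(0,0)$, and let $a_i$ be given by Lemma \ref{lfold}. Let $N_i$ be the first time after the jump at which $y_n$ passes the ordinate of $B_{i+1}$. By Lemma \ref{lslow}, $\mathcal C_{i+1}^{-1}(\bz_{N_i})$ is bounded, so along a subsequence it converges to some $(\bar u,\bar s)$. The last limit in Lemma \ref{lslow} and \eqref{shift} give $\lambda_{i+1}\bar u=\bar u$. Hence $\bar u=0$.

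Now take $\tilde\bz_0=\mathcal C_i(u,s)$, where $(u,s,\al)$ is any convergent complex sequence whose limit satisfies $|\mathrm{Im}(s+\tau_i'\al)|<\rho$. Apply Lemma \ref{lfold} with $\sigma_0=s$, and then Lemma \ref{lslow} from $L_{i+1}$ to $B_{i+1}$. This gives the stated limit, with $a_i'=\bar s-\Psi_i(a_i)$. The sequence was arbitrary, so the convergence is locally uniform on a complex neighborhood of $\R^3$. The maps are holomorphic, so their derivatives converge as well.

The preceding estimates show that the orbits follow $\Gamma$. Finally, $\det D\Pi_{\tilde\e}=P_x+\CO(\e)$, and the fold and the jump take $o(1/\e)$ steps. Hence $\e\log\det D\Pi_{\tilde\e}^{N_i}$ converges to the integral of $\log P_x$ with respect to the slow time from $B_i$ to $B_{i+1}$, which is negative.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

Put $N=\sum_iN_i$. Use the chart $\mathcal C_1$, replacing $s$ by $\T=s+a_1+\tau_1'\al$. Let $\CR_j$ and $\CT_j$ represent $\Pi_{\tilde\e}^N$ and $\Pi_{\tilde\e}$ in these coordinates. By Proposition \ref{prop} and \eqref{shift},
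\begin{equation}\label{return}
\CR_j(u,\T)\to(0,h_\al(\T)),\qquad \CT_j(u,\T)\to(\lambda_1u,\T+1),
\end{equation}
where
\[
h_\al=h_{m,\al}\circ\dots\circ h_{1,\al},\qquad h_{i,\al}=\Psi_i+b_i+\tau_i\al .
\]
Here the $b_i$ are real constants and $\tau_i=\tau_i''+\tau_{i+1}'>0$. We call the maps $h_{i,\al}$ the \emph{factors}. Their critical points do not depend on $\al$.

\subsection{The invariant torus}

\begin{proof}[Proof of Theorem \ref{thmA}$(i)$]
It suffices to prove the conclusion along a subsequence of an arbitrary sequence $\e_j\to0$. Take $\al=0$. Each $\CM_i$ has mean $1$ and no zeros, so $h=h_0$ is a diffeomorphism.

We first make $\CT_j$ a translation. The map $\Theta(u,\T)=(\lambda_1^{-\T}u,\T)$ conjugates the limit of $\CT_j$ to the translation by $(0,1)$. Take a smooth compactly supported $\chi(\T)\geq0$ with $\sum_n\chi(\T+n)=1$. On a large fixed compact set, define
\[
\Theta_j=\frac{\sum_n(\chi\circ\CT_j^n)\,\big(\Theta\circ\CT_j^n-(0,n)\big)}{\sum_n\chi\circ\CT_j^n},
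\]
where $n$ runs over a sufficiently large fixed interval. Then $\Theta_j\to\Theta$ smoothly, and $\Theta_j\circ\CT_j=\Theta_j+(0,1)$.

Since $\CR_j$ commutes with $\CT_j$, in the coordinates $\Theta_j$ it induces a map of the annulus $[-1,1]\times\R/\Z$. These maps converge smoothly to $(v,\T)\mapsto(0,h(\T))$. For large $j$, the graph transform \cite{HPS} gives an attracting, $r$-normally hyperbolic invariant graph of class $C^r$. On it, $\CR_j$ acts as a diffeomorphism $\hat h_j\to h$.

Let $\gamma(\T)$ parametrize the lift of this graph in the $(x,y)$-plane, and extend $\gamma$ forward by $\gamma(\T+1)=\Pi_\e(\gamma(\T))$. Then $\gamma(\T+N)=\gamma(\hat h_j(\T))$. So $\gamma$ is an immersion of the circle obtained by identifying $\T+N$ with $\hat h_j(\T)$. Its image is invariant and, by Proposition \ref{prop}, lies in $\mathcal U$.

To see that it is embedded, suppose that two points of the circle have the same image. After iterating, we may assume that one of them is in $[0,1]$. The image of the other is then $\CO(\e)$-close to $B_1$. Orbits follow the simple curve $\Gamma$, and near $B_1$ their ordinates move monotonically with steps of order $\e$. So the second point is at bounded distance from $0$ or from $N$. Both points are thus represented in a fixed bounded interval, on which $\gamma$ is injective.

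Finally, every orbit near the curve returns to the fundamental domain after $N+\CO(1)$ steps, and the return map is the annulus map above. Hence the curve is attracting and normally hyperbolic for $\Pi_\e$.
\end{proof}

\subsection{A tangency for the limit family}
The transversality required in \eqref{tang} needs no additional hypothesis. It follows from analyticity and from the unbounded rotation in $\al$.

\begin{lemma}\label{lcircle}
Suppose that $\Psi_1'(c)=0$ and $\Psi_1''(c)\neq0$. Then there are integers $n\geq1$ and $k$, and $\al_*\in\R$, with the following properties. For $\al$ near $\al_*$, the map $H_\al=h_\al^n-k$ has a fixed point $p(\al)$ with nonconstant multiplier $\mu(\al)>1$. Moreover, arbitrarily close to $p(\al_*)$ there is a point $\T_*$ such that, for some $l\geq1$, the function $D(\T,\al)=H_\al^l(\T)-p(\al)$ satisfies \eqref{tang} at $(\T_*,\al_*)$.
\end{lemma}

\begin{proof}
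Every nonempty composition of consecutive factors differs from the identity by a positive multiple of $\al$ plus a bounded function. It is also analytic in $\al\in\R$. Hence the following holds.
\begin{itemize}
\item[$(*)$] The set of $\al$ for which a given such composition sends a given point to another given point, or to a fixed point of a given map $h_\al^n-k$, is discrete.
\end{itemize}

\emph{Step 1: an active parameter.} Define
\begin{gather*}
\rho_+(\al)=\inf_{n\geq1}\tfrac1n\max(h_\al^n-\mathrm{id}),\qquad \rho_-(\al)=\sup_{n\geq1}\tfrac1n\min(h_\al^n-\mathrm{id}),\\
\bar\rho(\al)=\limsup_{n\to\infty}\tfrac1n h^n_\al(c).
\end{gather*}
By subadditivity, $\rho_-\leq\bar\rho\leq\rho_+$. The function $\rho_+$ is upper semicontinuous and $\rho_-$ is lower semicontinuous. Call $\al_0$ \emph{active} if, on each neighborhood of $\al_0$, the oscillation of $\al\mapsto h_\al^n(c)$ is unbounded in $n$. The inactive parameters form an open set on which $\bar\rho$ is locally constant.

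We claim that $\rho_-(\al_0)<\rho_+(\al_0)$ at some active $\al_0$. Suppose not. Then $\bar\rho$ is continuous at active parameters, by semicontinuity. It is also rational there, because $h_\al$ is not injective and so has a periodic point by Theorem \ref{thm:circle}. Thus $\bar\rho$ is continuous on $\R$ and takes countably many values, so it is constant. This contradicts $\bar\rho(\al)\to\infty$ as $\al\to\infty$.

\smallskip
\emph{Step 2: a repelling point.} Take a large prime $n$ and an integer $k$, not divisible by $n$, with
\[
n\rho_-(\al_0)+3<k<n\rho_+(\al_0)-3 .
\]
For $H=H_{\al_0}$, there are $\T_1<\T_2<\T_1+1$ with $H(\T_1)<\T_1-3$ and $H(\T_2)>\T_2+3$. Let $p$ be the largest fixed point of $H$ in $[\T_1,\T_2]$. It has period $n$ on the circle, and $H'(p)\geq1$. By Theorem \ref{thm:circle}, $H'(p)>1$. So $p$ has an analytic continuation $p(\al)$, with multiplier $\mu(\al)>1$.

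If $\mu$ were constant, the implicit function theorem and the compactness of the circle would continue $p(\al)$ to all $\al\in\R$. But $H_\al$ has no fixed point for large $\al$. Hence $\mu$ is not constant.

Let $\Lambda_\al:\R\to\R$ be the linearizing map, analytic in $(w,\al)$, defined by
\[
\Lambda_\al(0)=p(\al),\qquad \Lambda_\al'(0)=1,\qquad H_\al(\Lambda_\al(w))=\Lambda_\al(\mu(\al)w).
\]
The interval $J_\al=\Lambda_\al((0,\infty))$ is the union of the forward images of any small right neighborhood of $p(\al)$. Since $H>\mathrm{id}$ on $(p,\T_2]$, the interval $J_{\al_0}$ contains $(p,\T_2+3]$. It therefore contains $H(\T_1+1)<\T_1-2$. Consequently, for $\al$ in a neighborhood $U$ of $\al_0$, the interior of $J_\al$ contains $p(\al)\pm1$. It follows that $J_\al\pm1\subset J_\al$, that is, $J_\al=\R$ for $\al\in U$.

\smallskip
\emph{Step 3: the tangency.} Since $\al_0$ is active, $H_\al^{l_0}(c)-p(\al)$ crosses an integer on $U$ for some $l_0\geq1$. Translating $c$ by that integer, we find $\al_1\in U$ at which $H_\al^{l_0}(c)-p(\al)$ changes sign. We work on the side of $\al_1$ where this difference is positive.

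Since $J_{\al_1}=\R$, both $\Lambda_{\al_1}-c$ and $\Lambda_{\al_1}-p(\al_1)$ have positive zeros of odd multiplicity. By Puiseux's theorem, we can write $\al=\al_1\pm t^\ell$, with $t\geq0$, and find positive functions $w_0(t)$ and $w_1(t)$, analytic at $t=0$, such that
\[
\Lambda_\al(w_0)=c,\qquad \Lambda_\al(w_1)=p(\al).
\]
For small $t>0$ we have
\begin{equation}\label{nondeg}
\Lambda_\al'(w_0)\neq0,\qquad \Lambda_\al'(w_1)\neq0,\qquad (H_\al^{l_0})''(c)\neq0 .
\end{equation}
Indeed, by the chain rule, a failure of \eqref{nondeg} means that a critical point of a factor is sent to $c$, to $p(\al)$, or to a critical point of a factor, by a nonempty composition of bounded length. This is excluded by $(*)$.

Write $H_\al^{l_0}(c)=\Lambda_\al(w_2(t))$, where $w_2(t)=Ct^d+\dots$ is analytic, with $C>0$ and $d\geq1$. The function $\log(w_1/w_2)/\log\mu$ tends to $+\infty$ as $t\to0^+$, and its derivative is asymptotic to $-d/(t\log\mu)$. So it crosses a large integer $l_1$ with nonzero derivative, at a small $t>0$. Let $\al_*$ be the corresponding parameter.

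There $\mu^{l_1}w_2-w_1$ has a simple zero. By \eqref{nondeg}, so does
\[
H_\al^{l_0+l_1}(c)-p(\al)=\Lambda_\al(\mu^{l_1}w_2)-\Lambda_\al(w_1).
\]
Also by \eqref{nondeg}, $c$ is a nondegenerate critical point of $H_{\al_*}^{l_0+l_1}$. Finally, take $\T_*=\Lambda_{\al_*}(\mu^{-l_2}w_0)$ with $l_2$ large. The map $H_{\al_*}^{l_2}$ sends $\T_*$ to $c$ and is a local diffeomorphism there. Hence \eqref{tang} holds with $l=l_0+l_1+l_2$.
\end{proof}

\subsection{Strange attractors}

\begin{proof}[Proof of Theorem \ref{thmA}$(ii)$]
Relabel the jumps so that $\CM_1=\Psi_1'$ has a simple zero. If no constant $C_0$ works, there is a sequence $\e_j\to0$ such that the conclusion fails on the interval $|\e-\e_j|\leq j\e_j^2$. Pass to a subsequence satisfying \eqref{return}, and apply Lemma \ref{lcircle}.

The map $\mathcal H_j=\CT_j^{-k}\circ\CR_j^n$ represents the iterate $\Pi_{\tilde\e}^{nN-k}$. It converges to $(u,\T)\mapsto(0,H_\al(\T))$, with all derivatives in $(u,\T,\al)$, on compact sets. The limit has a hyperbolic fixed point $(0,p(\al))$, with eigenvalues $0$ and $\mu(\al)$.

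Local invariant manifolds depend continuously on the family in the $C^3$ topology, also when the limit map is not invertible (see \cite{HPS,PT}). Thus $\mathcal H_j$ has a saddle whose local unstable and stable manifolds, of fixed size, converge to $\{u=0\}$ and $\{\T=p(\al)\}$, jointly with the parameter.

Choose $\T_*$ inside this local unstable manifold. Apply $\mathcal H_j^l$ to the point of the local unstable manifold with coordinate $\T$, and let $D_j(\T,\al)$ be the distance, measured in the $\T$-direction, from its image to the local stable manifold. Then $D_j\to H_\al^l(\T)-p(\al)$ in $C^2$ near $(\T_*,\al_*)$. By the implicit function theorem, $D_j$ satisfies \eqref{tang} at some point $(\T_j,\al_j)\to(\T_*,\al_*)$. This is a generic homoclinic tangency of the diffeomorphism $\mathcal H_j$.

Let $\lambda^{(j)}$ and $\mu^{(j)}$ be the eigenvalues of the saddle. They are positive, and $\mu^{(j)}\to\mu(\al)$. By Proposition \ref{prop}, $\e_j\log\lambda^{(j)}\to-C$, where $C>0$ does not depend on $\al$. Hence $\lambda^{(j)}\mu^{(j)}<1$ for large $j$, and
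\[
\e_j\,\frac{\log\lambda^{(j)}}{\log\mu^{(j)}}\to-\frac{C}{\log\mu(\al)},
\]
which is not constant. So Theorem \ref{thm:tang} applies for large $j$. The closure of the $\Pi_{\tilde\e}$-orbit of the tangency lies in $\mathcal U$, by Proposition \ref{prop}. Since $\al_j$ is bounded, we obtain (a) and (b) inside $|\e-\e_j|\leq j\e_j^2$, a contradiction.
\end{proof}

\section{Strange attractors in the forced van der Pol equation}\label{sec:B}

Multiply the time by $k$ and shift the phase of the forcing. Equation \eqref{vdp} becomes
\begin{equation}\label{lien}
\dot x=x-\frac{x^3}{3}+y+b\cos\Omega t,\qquad \dot y=-\e x,
\end{equation}
where $\e=k^{-2}$, $\Omega=\omega/k$ and $b=E/(k\omega)$. This has the form \eqref{main}, with $T=2\pi/\Omega$. It is invariant under $(t,x,y)\mapsto(t+T/2,-x,-y)$. In Theorem \ref{thmB}, $b=q\Omega^2/2$.

\subsection{The relaxation cycle}

\begin{lemma}\label{lcycle}
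For $0<b<2/3$ and $\Omega>0$, system \eqref{lien} satisfies {\bf A1}, {\bf A2} and {\bf A3} with $m=2$. The function $\CM_2$ is a translate of $\CM_1$.
\end{lemma}

\begin{proof}
The map $P(\cdot,y)$ is defined on $\R$, and $P_y>0$. If $\varphi$ denotes the flow of the fast equation, the Schwarzian derivative of $P(\cdot,y)$ is $-2\int_0^T(\p_x\varphi)^2dt<0$. So $P_x^{-1/2}$ has positive second derivative, and $P-x$ has at most three zeros, counted with multiplicity.

For every $y$, the function $P-x$ is positive near $-\infty$ and negative near $+\infty$. For $y=0$, it is negative at $x=-1$ and positive at $x=1$, because $b<2/3$. Thus it has three simple zeros. Let $x_0$ be the middle one. The corresponding periodic solution is symmetric, so its mean is zero.

Let $\bar y<0$ be the smallest $y$ for which $P-x$ has a zero in $[x_0,\infty)$. For $\bar y\leq y<0$, the function $P-x$ is negative at $x_0$. Hence it has three simple zeros for $\bar y<y\leq0$. At $y=\bar y$ it has a double zero to the right of $x_0$ and a simple zero to the left of $x_0$. These give the points $F_1$ and $L_2$. The symmetry provides the corresponding description for $0\leq y\leq-\bar y$.

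Let $Z_1$ consist of the largest zeros for $|y|\leq|\bar y|$. They lie to the right of $x_0$ and, except for $F_1$, they satisfy $P_x<1$. Periodic solutions of the fast equation with different values of $y$ never meet, since their difference could cross zero in only one direction. So the periodic solutions on $Z_1$ lie above the symmetric one, and $G=-\int_0^Tx\,dt<0$ on $Z_1$. The arc $Z_2$ is obtained by symmetry. This proves {\bf A1}--{\bf A3}.

The conditions \eqref{fatou} are preserved by smooth conjugacies, so the symmetry carries the family $\varphi_1$ to the family $\varphi_2$, up to a translation of $\T$. The last claim now follows from \eqref{M}.
\end{proof}

\subsection{The jump function}
Let $w=w_q$, and define
\[
I(s)=\frac{\int_0^sw^{-2}}{\int_0^\pi w^{-2}},\qquad \zeta(\T)=I^{-1}(-\T).
\]

\begin{lemma}\label{ljump}
Fix $q>0$ and let $b=q\Omega^2/2$. As $\Omega\to0$, with a suitable origin of $\T$, the function $\CM_1$ converges in $C^1(\R/\Z)$ to
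\[
\CM_0(\T)=\frac12\Big(3\kappa(q)\,\frac{w(\zeta(\T))^2}{w(0)^2}-1\Big).
\]
\end{lemma}

\begin{proof}
Put $\nu=\Omega/2$, $s=\nu t$ and $y=-2/3-\nu^2a$. With
\[
c(s)=2q\cos2s-a,\qquad Q(x)=\tfrac13(1-x)^2(2+x),
\]
the fast equation becomes
\begin{equation}\label{xeq}
\nu\,\frac{dx}{ds}=-Q(x)+\nu^2c(s).
\end{equation}
In the variable $v=(x-1)/\nu$, it reads
\begin{equation}\label{ric}
\frac{dv}{ds}=c(s)-v^2-\frac\nu3v^3 .
\end{equation}

\emph{Step 1: the fold.} For $\nu=0$, equation \eqref{ric} is the Riccati equation of \eqref{mathieu}. At $a=a_0(q)$ it has the periodic solution $w'/w$, with multiplier $1$. The derivatives of its period map twice in $v$ and once in $a$ are negative, so this is a nondegenerate fold. By the implicit function theorem, it continues analytically to a fold at $a=a_\nu$ for small $\nu$. This fold has $y<0$ and $x$ close to $1$, while $x_0$ is close to $0$. By the proof of Lemma \ref{lcycle}, it is $F_1$. From now on $a=a_\nu$.

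For $\nu=0$, the solutions leaving the fold are
\[
v(s,\T)=\frac{w'(s)}{w(s)}+\frac{I'(s)}{\T+I(s)},\qquad s<\zeta(\T).
\]
Since $v(0,\T)=I'(0)/\T$, the parameter $\T$ is the Fatou parameter. These solutions tend to $-\infty$ as $s\to\zeta(\T)$.

For $\nu>0$, write $x(s,\T)=1+\nu v_\nu(s,\T)$ for the family $\varphi_1$. Fix $\T_0\in\R$ and $s_0<\zeta(\T_0)$. By the Appendix, we can normalize $\T$ so that $v_\nu\to v$ for $s\leq s_0$ and for $\T$ in a complex neighborhood of $\T_0$, with $|\p_\T v_\nu|\leq C/(1+s^2)$. Therefore
\begin{equation}\label{tail}
\int_{-\infty}^{s_0}\p_\T x\,ds=\CO(\nu)
\end{equation}
on that neighborhood.

\smallskip
\emph{Step 2: the landing.} On the complex disc $|x+2|\leq\nu$ we have $\mathrm{Re}\,Q'\geq2$. So, along horizontal lines in the strip $|\mathrm{Im}\,s|<1$, this disc is forward invariant for \eqref{xeq}, and distances in it contract at least at the rate $2/\nu$. Hence the disc contains a periodic solution $x_L(s)$, holomorphic on the strip, which attracts all solutions entering it. This is the periodic solution corresponding to $L_2$.

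\smallskip
\emph{Step 3: the jump.} We claim that
\[
A_\nu(\T)=\int_{s_0}^\infty\big(x(s,\T)-x_L(s)\big)\,ds
\]
converges to $3(\zeta(\T)-s_0)$, with all derivatives, near $\T_0$.

Choose $R\geq8$ so large that $|c|\leq R^2/4$ on the strip and $v(s,\T_0)>-R$ for $s\leq s_0$. The solution $v(\cdot,\T_0)$ crosses $-R$ transversally. So the time $s_1(\T,\nu)$ at which $v_\nu=-R$ is holomorphic in $\T$ near $\T_0$, and it converges as $\nu\to0$. The part of $A_\nu$ between $s_0$ and $s_1$ equals $3(s_1-s_0)+\CO(\nu)$.

On the real interval $-2+\nu\leq x\leq1-\nu R$ we have $Q\geq\nu^2R^2/2$ for small $\nu$. We use $x$ as the independent variable there. As long as $s$ stays in the strip,
\[
\frac{ds}{dx}=\frac{\nu}{-Q(x)+\nu^2c(s)},\qquad \Big|\frac{ds}{dx}\Big|\leq\frac{2\nu}{Q(x)} .
\]
The integral of $2\nu/Q$ over this interval is $2/R+o(1)$. Thus $s$ does stay in the strip, and the time $s_2(\T,\nu)$ at which $x=-2+\nu$ is holomorphic in $\T$ and uniformly bounded.

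The integral of $2\nu(1-x)/Q$ over the same interval is $\CO(\nu|\log\nu|)$. Hence the part of $A_\nu$ between $s_1$ and $s_2$ is holomorphic and equals $3(s_2-s_1)+o(1)$. By Step 2, the remaining part, taken along the horizontal ray from $s_2$, is holomorphic and $\CO(\nu^2)$. Altogether,
\[
A_\nu(\T)=3\big(s_2(\T,\nu)-s_0\big)+o(1)
\]
on a fixed complex neighborhood of $\T_0$.

For real $\T$, we have $s_2\to\zeta(\T)$. Indeed, for each $R'>R$, the time at which $v_\nu=-R'$ converges to the corresponding time for $v$, and the time remaining until $s_2$ is at most $2/R'+o(1)$. The claim follows from Vitali's theorem.

\smallskip
\emph{Step 4: conclusion.} The mean values of the periodic solutions at $F_1$ and $L_2$ tend to $1$ and $-2$, respectively. Since $g=-x$ and the period in $s$ is $\pi$, formula \eqref{M}, estimate \eqref{tail} and Step 3 give
\[
\CM_1(\T)\to\frac{1+\frac3\pi\zeta'(\T)}{-2}
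\]
in $C^1$ near $\T_0$. Here $\zeta'=-w(\zeta)^2\int_0^\pi w^{-2}$, so the limit is $\CM_0$. As $\T_0$ was arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lmat}
For $q>0$ we have $w_q'>0$ on $(0,\pi/2)$. The function $\kappa$ is continuous and strictly decreasing, with $\kappa(0)=1$ and $\kappa(q)\to0$ as $q\to\infty$.
\end{lemma}

\begin{proof}
Let $q_2>q_1\geq0$, and let $w_2,w_1$ be the ground states. The Wronskian $w_2'w_1-w_1'w_2$ vanishes at $0$ and at $\pi/2$. Its derivative is
\[
\big(2(q_2-q_1)\cos2s-a_0(q_2)+a_0(q_1)\big)\,w_1w_2 .
\]
The first factor is strictly decreasing on $[0,\pi/2]$, so the Wronskian is positive on $(0,\pi/2)$. Thus $(w_2/w_1)'>0$ there. Taking $q_1=0$, for which the ground state is constant, gives the first claim. For general $q_1$ we get $\kappa(q_2)<\kappa(q_1)$. Continuity holds because the ground state is simple.

Testing the Rayleigh quotient with a constant gives $a_0(q)\leq0$. So $w''\geq qw$ on $[0,\pi/6]$, and $w(s)\geq w(0)\cosh(\sqrt q\,s)$ there. Since $w$ is increasing, $w(0)/w(s)\to0$ as $q\to\infty$ for each $s\in(0,\pi/2]$. Dominated convergence gives $\kappa(q)\to0$.
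\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lmat}, the minimum of $\CM_0$ is $(3\kappa(q)-1)/2$, attained where $\zeta=0$.

If $q<q_*$, this minimum is positive. By Lemmas \ref{lcycle} and \ref{ljump}, both jump functions are positive for small $\Omega$, and Theorem \ref{thmA}$(i)$ applies.

If $q>q_*$, the minimum is negative. Since $\CM_0$ has mean $1$, it is positive at its maximum, where $\zeta=\pi/2$. Its derivative does not vanish for $0<\zeta<\pi/2$. So $\CM_0$ has a simple zero, and by Lemma \ref{ljump} so does $\CM_1$ for small $\Omega$. Theorem \ref{thmA}$(ii)$ applies. Under $\e=k^{-2}$, an interval of length of order $\e_0^2$ corresponds to an interval of length of order $1/k_0$. This proves $(ii)$.

Finally, $\CM_1$ depends continuously on $(b,\Omega)$ in the $C^1$ topology, by the Appendix. So it has a simple zero for a nonempty open set of $(b,\Omega)$. For each such pair, strange attractors occur for a set of $\e$ of positive measure. The map $(k,\omega,E)\mapsto(\e,\Omega,b)$ is a diffeomorphism of the positive octant, and the last assertion follows from Fubini's theorem.
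\end{proof}

\section*{Appendix: The Fatou parametrization}

Let $P(x)=x+\beta x^2+\CO(x^3)$ be real-analytic, with $\beta\neq0$. The inverse of the repelling Fatou coordinate of $P$ (see \cite{Mil,Shi}) is a univalent function $X$ on a left half-plane. It is real on the real axis, it satisfies $X(\T+1)=P(X(\T))$, and
\begin{equation}\label{decay}
\beta\,\T X(\T)\to-1,\qquad \beta\,\T^2X'(\T)\to1\qquad\text{as }\mathrm{Re}\,\T\to-\infty .
\end{equation}
Suppose that $P$ depends analytically on parameters and keeps a nondegenerate fixed point of multiplier $1$. Then $X$ can be chosen to depend continuously on the parameters, and the half-plane and the estimates \eqref{decay} are locally uniform.

It follows from \eqref{decay} that
\begin{equation}\label{affine}
\frac{X(\T+\sigma)-X(\T)}{X(\T+1)-X(\T)}\to\sigma\qquad\text{as }\T\to-\infty,
\end{equation}
locally uniformly in $\sigma\in\mathbb C$. In particular, \eqref{fatou} holds. If $\tilde X$ is another solution of \eqref{fatou}, then $X^{-1}\circ\tilde X$ commutes with $\T\mapsto\T+1$ and its derivative tends to $1$ at $-\infty$. Hence it is a translation.

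Under {\bf A2} and {\bf A3}, the functional equation extends $X_i$ to a diffeomorphism from $\R$ onto $I_i$. Since $L_{i+1}$ is hyperbolic and attracting, $X_i$ is holomorphic on a horizontal strip. On that strip, $X_i'$ decays exponentially as $\mathrm{Re}\,\T\to+\infty$, and by \eqref{decay} it is $\CO(|\T|^{-2})$ as $\mathrm{Re}\,\T\to-\infty$. The series following \eqref{M} therefore converges locally uniformly on the strip. This shows that $\CM_i$ is analytic and depends continuously on the parameters, together with its derivatives.

\end{document}
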